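# Non-admissible vertex operator algebras of Argyres-Douglas theories from affine cells

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute vacuum characters and nilpotent associated varieties of the vertex operator algebras proposed by Song, Xie and Yan for the Argyres-Douglas theories $(J^b[k],Y)$, without assuming that the level is admissible. The character is a sum over the root lattice whose coefficients count invariants of an explicit reductive group. The formula covers their whole list of values of $b$, every rational level above the critical one in type $A$, and every non-critical quasi-lisse level of type $ADE$. At every rational level above the critical one, we also decide which Drinfeld-Sokolov reductions are nonzero. This proves the nilpotent part of a conjecture of Shan, Yan and Zhao in type $D$, and at integer levels in type $E$.

## 1 Introduction

Every 4d $\mathcal N=2$ SCFT determines a vertex operator algebra (VOA) whose character is the Schur index [1]. Its associated variety is expected to be the Higgs branch [2]. For the Argyres-Douglas (AD) theory $(J^b[k],Y)$, with $J$ simply laced of Coxeter number $h$, Song, Xie and Yan [3] proposed

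$$\mathcal V_Y=H_f(\mathcal V),\qquad \mathcal V=L_{-h+\kappa}(J),\qquad \kappa=\frac bu,\qquad u=b+k .$$

Here $\mathcal V$ is the simple affine VOA, and $H_f$ is Drinfeld-Sokolov reduction for an element $f$ of the nilpotent orbit $Y$. Throughout, $b$ and $u$ are arbitrary coprime positive integers.

The closed formulas of [3] require $b=h$. The level is then admissible, so the characters of Kac and Wakimoto [4] and the varieties of Arakawa [5] apply. The case $b<h$ was left open.

Several parts of this problem have since been settled. Kac and Wakimoto [6] found the character for $A_{N-1}$ at level $-1$. Bezrukavnikov, Kac and Krylov [7] treated the subregular cases, where $J$ has exactly one root of height $b$. Associated varieties were found at special levels in [8, 9]. Shan, Yan and Zhao [10, 11] conjectured the variety $X_{\mathcal V}$ in general, and in particular that

$$X_{\mathcal V}\cap\mathcal N=\overline{\mathbf d^{(u)}\mathbb O(b)} . \tag{1.1}$$

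Here $\mathcal N$ is the nilpotent cone, $\mathbb O(b)$ is the dense orbit in $\{e\in\mathcal N:(\operatorname{ad}e)^{2b}=0\}$, and $\mathbf d^{(u)}$ is the covering duality of [12]. Adamović, Dai and Sun [13] classified the quasi-lisse levels, those with $X_{\mathcal V}\subset\mathcal N$. They determined $X_{\mathcal V}$ at these levels in rank at most six and for $E_7,E_8$. The varieties in type $A$ are determined in [14].

We prove two results, in notation explained in section 2.

- **Theorem 1.** Suppose that the roots of height $b$ form a base of the system $\Delta_b$ of roots whose height is divisible by $b$. Then, for every $Y$,

$$\boxed{\ \operatorname{ch}\mathcal V_Y=\frac{K_Y(z)}{|W_b|}\sum_{\gamma\in Q}\dim V_\gamma^{\Gamma}\;\,q^{\,u\left(\frac b2|\gamma|^2+(\rho,\gamma)\right)}\,\chi_{b\gamma}(zq^{x})\ } \tag{1.2}$$

  The hypothesis holds for every $b$ listed in [3]. For those without mass parameters, the coefficient is $\prod_{\operatorname{ht}\alpha=b}\big(1+(\alpha,\gamma)\big)$.

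- **Theorem 2.** For all coprime $b,u\ge1$ and every nilpotent $f$,

$$\boxed{\ H_f(\mathcal V)\neq0\iff f\in X_{\mathcal V}\iff \mathbb O(b)\subset\overline{\mathbf d^{(u)}(f)}\ } \tag{1.3}$$

  Consequently (1.1) holds in types $A$ and $D$ for all $u$, and in type $E$ for $u=1$.

Theorem 1 extends the formulas of [4, 6, 7] from at most one singular positive root to arbitrarily many. Theorem 2 and [13] together give $X_{\mathcal V}$ at every non-critical quasi-lisse level of type $D$, in any rank. This includes the family $D_N^N[k]$ of [3].

Our methods build on earlier ideas. Computing characters through coherent sheaves is the strategy of [7], which rests on Bezrukavnikov's work [15]. The role of a particular cell, and of twisting functors, was anticipated in [16]. Lemma 1 is modelled on Ostrik's link between cells and tensor ideals [17]. Section 5 parallels the computation of $p$-adic wavefront sets by restriction to parahoric subgroups [18]. Cell theory also enters the study of maximal ideals in [19], with which we have not compared our results in detail.

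Section 2 attaches group-theoretic data to the punctures. Section 3 locates the vacuum module among the cells. Sections 4 and 5 prove the two theorems and give examples, and section 6 lists what remains open. The appendix states the facts (A1)–(A5) that we quote about cells.

## 2 Argyres-Douglas theories and their punctures

Let $G$ be the adjoint group of $J$, with roots $\Delta$ of squared length two. Write $Q\subset P$ for the root and weight lattices, $W$ for the Weyl group, $\epsilon$ for its sign character and $\rho$ for the Weyl vector. For any $\lambda\in P$, the virtual character $\chi_\lambda$ is defined by Weyl's formula.

### 2.1 Irregular singularity

Let $W_b$ and $\rho_b$ be the Weyl group and Weyl vector of $\Delta_b$, and put $m=|\Delta_b^+|$. We call the hypothesis of Theorem 1 condition (L).

Condition (L) is automatic when $2b\ge h$, since no root then has height $2b$. It is also clear in type $A$.

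In type $D_N$, label the coordinates by their entries $0,\dots,N-1$ in $\rho$. The root $\varepsilon_i\pm\varepsilon_j$ then has height $i\pm j$. Reducing the indices modulo $b$ shows that the only possible extra simple root is $\varepsilon_{b/2}+\varepsilon_{3b/2}$. So (L) holds exactly when $b$ is odd or $3b\ge 2N$.

In type $E$, inspection of the root systems shows that (L) fails only for $b=2,3$ in $E_6$ and $E_7$, and for $b=2,3,4,5,8$ in $E_8$. The bases of all the $\Delta_b$ are classified in [20]. Every $ADE$ level in the quasi-lisse list of [13, Theorem 1.1] satisfies (L).

Assume (L). Then $\rho/b-\rho_b$ is orthogonal to $\Delta_b$. The roots of height $b$ form an antichain, so they are $W$-conjugate to a set of simple roots [21]. Thus $\Delta_b$ is the root system of a Levi subgroup $G_b\subset G$.

Choose a parabolic subgroup $\Pi=G_bU$ and an element $e_b$ of the dense $\Pi$-orbit in $\mathfrak u=\operatorname{Lie}U$. We make two definitions.

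- $\Gamma$ is a maximal reductive subgroup of the stabilizer $Z_\Pi(e_b)$, conjugated into $G_b$.
- $V_\gamma$ is the virtual representation of $G_b$ given by Weyl's formula with highest weight $\gamma\in Q$. The integer $\dim V_\gamma^\Gamma$ counts its invariants with sign.

We show in section 4 that $e_b\in\mathbb O(b)$. For the singularities of [3] this gives the table below. In each row the reductive centralizer of $e_b$ in $G$ is connected, so it equals $\Gamma$.

| $J$ | $b$ | $m$ | $\mathbb O(b)$ | $\Gamma$ |
|---|---|---|---|---|
| any | $h$ | $0$ | principal | $1$ |
| $D_N$, $N$ even | $N$ | $N/2-1$ | $[N+1,N-1]$ | $1$ |
| $E_6,E_7,E_8$ | $9,14,24$ | $1$ | subregular | $1$ |
| $E_8$ | $20$ | $2$ | $E_8(a_2)$ | $1$ |
| $A_{N-1}$, $N\geq3$ | $N-1$ | $1$ | $[N-1,1]$ | $\mathbb C^\times$ |
| $D_N$, $N$ odd | $N$ | $(N-1)/2$ | $[N,N]$ | $\mathbb C^\times$ |
| $E_6$ | $8$ | $2$ | $D_5$ | $\mathbb C^\times$ |

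The last three rows are the singularities with a mass parameter.

### 2.2 Regular singularity

Conjugate $f$ so that it is distinguished in a standard Levi subalgebra $\mathfrak l$, with centre $\mathfrak z$. Let $x$ be half the neutral element of an $\mathfrak{sl}_2$-triple for $f$ in $\mathfrak l$, chosen dominant for $\mathfrak l$. Distinguished elements are even, so $(\alpha,x)\in\mathbb Z$ for $\alpha\in\Delta_{\mathfrak l}$. Put

$$\Delta_x=\{\alpha\in\Delta_{\mathfrak l}:(\alpha,x)\in u\mathbb Z\},\qquad \Delta_0=\{\alpha\in\Delta_{\mathfrak l}:(\alpha,x)=0\}.$$

Their Weyl groups $W_x\supset W_0$ have longest elements $w_x$ and $w_0$. The subgroup $W_0$ is standard parabolic in $W_x$.

Let $R_j$ be the multiplicity space of spin $j$ in $J$, and let $z\in\exp\mathfrak z$ be the flavor fugacity. As in [3], set

$$K_Y(z)=\operatorname{PE}\Big[\sum_j\frac{q^{j+1}}{1-q}\operatorname{tr}_{R_j}(z)\Big],$$

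where PE is the plethystic exponential.

The covering dual $\mathbf d^{(u)}(f)$ is the dense orbit in the variety of the maximal primitive ideal of $U(J)$ with infinitesimal character $x/u$. We use the normalization of [11]. This orbit is induced from the orbit defined in the same way for $\mathfrak l$ [12, Theorem 1.1].

## 3 Vertex operator algebra and affine cells

Condition (L) is not needed in this section.

### 3.1 Characters and numerators

Let $M(\mu)$ and $L(\mu)$ be the affine Verma and simple modules with highest weight $\mu-\rho$. Their lowest conformal weight is $(|\mu|^2-|\rho|^2)/2\kappa$. The *numerator* $n_N$ of a module $N$ in category $\mathcal O$ is defined by

$$\operatorname{ch}N=\sum_\mu n_N(\mu)\operatorname{ch}M(\mu).$$

We write $c$ for the numerator of $\mathcal V=L(\rho)$. It is antisymmetric under $W$. Functions on $P$ will also be regarded as linear forms on $\mathbb Q[P]$.

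The functor $H_f$ is exact on graded $J[t]$-integrable modules. Moreover $\mathcal V_Y\ne0$ exactly when $f\in X_{\mathcal V}$, and then $X_{\mathcal V_Y}=X_{\mathcal V}\cap S_Y$, where $S_Y$ is the Slodowy slice [5].

Put $E_\lambda=(\lambda,\lambda+2\rho)/2\kappa$. The reduction of the Weyl module with highest weight $\lambda$ has character $K_Yq^{E_\lambda}\chi_\lambda(zq^x)$ [5, 22]. Its lowest exponent tends to infinity with $|\lambda|$, so exactness gives

$$\operatorname{ch}\mathcal V_Y=K_Y(z)\sum_{\lambda\ \mathrm{dominant}}\psi_\lambda\,\chi_\lambda(zq^x),\qquad \psi_\lambda=c(\lambda+\rho)\,q^{E_\lambda}. \tag{3.1}$$

This is the TQFT form of the index, with $\psi_\lambda$ the wave function of the irregular puncture.

The integral Weyl group of $\mathcal V$ is $\widehat W=W\ltimes bQ$. Its simple reflections are those in the walls of the dominant alcove at the origin. Let $\xi$ be the point of $\widehat W\rho$ in the closed alcove. Its stabilizer $\widehat W_\xi\cong W_b$ has a longest element $w_\xi$, of length $m$.

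In $\mathcal H=\mathbb Q[\widehat W]$, let $C_y=\sum_gP_{g,y}(1)\,g$ be the Kazhdan-Lusztig basis, and let $D_y$ be the dual linear forms. For $y$ longest in $y\widehat W_\xi$, the theorem of Kashiwara and Tanisaki [23] says that $n_{L(y\xi)}$ is supported on $\widehat W\xi$ and that

$$n_{L(y\xi)}(\phi\, e^\xi)=D_y(\phi\, C_{w_\xi})\qquad(\phi\in\mathcal H). \tag{3.2}$$

The vacuum corresponds to the longest element $y_\rho$ with $y_\rho\xi=\rho$. It has no left descent in $W$, because $\rho$ is strictly dominant.

### 3.2 The cell of the vacuum

Put $A=\sum_{w\in W}\epsilon(w)w$. If $y$ has no left descent in $W$, then by (A1) the form $D_y$ vanishes on $(1+s)\mathcal H$ for each simple reflection $s\in W$. Hence

$$D_y(A\phi)=|W|\,D_y(\phi). \tag{3.3}$$

The same statement holds with left and right exchanged.

**Lemma 1.** *We have $AC_{y_\rho}=Ay_\rho C_{w_\xi}$. The elements $y_\rho$ and $w_\xi$ lie in the same two-sided cell.*

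*Proof.* Identify $\mathcal HC_{w_\xi}$ with $\mathbb Q[\widehat W\xi]$ by $gC_{w_\xi}\mapsto e^{g\xi}$. Inverting (3.2) shows that $C_{y_\rho}$ becomes $\sum_\nu[M(\nu):L(\rho)]\,e^\nu$.

Every $\nu$ in this sum has $|\nu|\le|\rho|$, by comparison of conformal weights. A regular integral weight with this property lies in $W\rho$, and $M(w\rho)$ contains $L(\rho)$ only for $w=1$. Since $A$ kills the singular weights, the first claim follows.

By (A1), $\mathbf a(y_\rho)\ge\mathbf a(w_\xi)=m$, and it suffices to exclude strict inequality. Let $\mathcal I$ be the two-sided ideal spanned by the $C_y$ with $\mathbf a(y)>m$, and suppose $C_{y_\rho}\in\mathcal I$. The first claim then gives $Ae^\rho\in\mathcal I\,\mathbb Q[P]$.

Multiplication by a $W$-invariant element of $\mathbb Q[P]$ commutes with $\widehat W$. Therefore

$$Ae^{\lambda+\rho}=\chi_\lambda\,Ae^\rho\in\mathcal I\,\mathbb Q[P]\qquad\text{for all }\lambda\in P .$$

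Projecting to the orbit $\widehat W\xi$ gives $A\mathcal HC_{w_\xi}\subset\mathcal I$.

By (A2), the left cell of $w_\xi$ contains an element $y$ with no left descent in $W$. Then $C_y\in\mathcal HC_{w_\xi}$, so $AC_y\in\mathcal I$. But $D_y(AC_y)=|W|$ by (3.3), whereas $D_y$ vanishes on $\mathcal I$ because $\mathbf a(y)=m$. This is a contradiction. ∎

The orbit attached to the cell of $w_\xi$ is $\mathbb O(b)$ [10, Theorem 4.2.1]. By (A3), it has codimension $2m$ in $\mathcal N$.

### 3.3 Translates of the vacuum

Since $n_{L(\nu)}(\mu)=0$ for $|\mu|<|\nu|$, every function on $\frac1uP$ has a unique locally finite expansion $\sum_\nu a_\nu n_{L(\nu)}$. Call the function *allowed* if $L(\nu)$ is a $\mathcal V$-module whenever $a_\nu\neq0$.

**Lemma 2.** *Allowed functions are stable under $W\ltimes\kappa P$.*

*Proof.* The group is generated by the simple reflections $s_i$ of the affine algebra and by the diagram automorphisms coming from $P/Q$. Each generator lifts to a composition of a spectral flow and an inner automorphism of $J$. Twisting by these preserves $\mathcal V$-modules. This settles the diagram automorphisms, which also preserve highest weight modules.

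Let $I$ be the maximal ideal of the universal affine VOA, and let $N=L(\nu)$ be a $\mathcal V$-module. The Ore localization $N[f_i^{-1}]$ at a Chevalley generator is a smooth module.

The operator $\operatorname{ad}f_i$ preserves the span of the modes $a_{(n)}$ with $a\in I$. It is locally nilpotent there, because it shifts the $J$-weight of $a$ by a fixed root without raising the conformal weight. So $a_{(n)}f_i^{-p}$ is a finite sum of operators $f_i^{-p'}a'_{(n')}$ with $a'\in I$. These kill the image of $N$. Hence $N[f_i^{-1}]$ is a $\mathcal V$-module.

The cokernel and kernel of $N\to N[f_i^{-1}]$, twisted by $s_i$, are therefore $\mathcal V$-modules. They are the values on $N$ of the twisting functor and its derived functor, and they lie in category $\mathcal O$ (see [24]). The difference of their numerators is $n_N\circ s_i$. Indeed, this identity can be checked after restriction to the $i$-th $\mathfrak{sl}_2$ and the Cartan subalgebra, where it is additive and holds for Verma modules.

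So $n_N\circ s_i$ is allowed. The conclusion extends to locally finite sums, since $s_i$ changes lengths of weights by a bounded amount. ∎

## 4 Schur index and TQFT

### 4.1 Wave function for the irregular puncture

Let $d$ be the Duflo involution in the right cell of $y_\rho$. It has no left or right descent in $W$, and $\mathbf a(d)=m$ by Lemma 1.

**Lemma 3.** *For every $b$ and every $\mu\in\widehat W\rho$,*

$$c(\mu)=D_d(\Theta_\mu),\qquad \Theta_\mu=\sum_{g\in\widehat W,\ g\rho=\mu}g .$$

*Proof.* Let $y$ be longest in $y\widehat W_\xi$. In the generic Hecke algebra, $C_y$ is a left multiple of $C_{w_\xi}$ and $C_{y_\rho^{-1}}$ is a right multiple of it. Also $C_{w_\xi}^2=\eta(v)C_{w_\xi}$, where $\eta$ is monic of degree $m$, is invariant under $v\mapsto v^{-1}$, and has $\eta(1)=|W_b|$.

The coefficient of $C_d$ in $C_yC_{y_\rho^{-1}}$ is therefore $\eta$ times a Laurent polynomial invariant under $v\mapsto v^{-1}$. The coefficient has degree at most $\mathbf a(d)=m$, so this Laurent polynomial is constant. By (A1) the constant is $\delta_{y,y_\rho}$. Setting $v=1$ gives

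$$D_d(C_yC_{y_\rho^{-1}})=|W_b|\,\delta_{y,y_\rho}.$$

Applying $g\mapsto g^{-1}$ to Lemma 1 gives $C_{y_\rho^{-1}}A=C_{w_\xi}y_\rho^{-1}A$. By the right-hand version of (3.3),

$$D_d(C_yC_{y_\rho^{-1}})=D_d(C_yC_{w_\xi}y_\rho^{-1})=|W_b|\,D_d(C_y\,y_\rho^{-1}).$$

These $C_y$ span $\mathcal HC_{w_\xi}$, so $D_d(\phi\,y_\rho^{-1})=D_{y_\rho}(\phi)$ on that space. Take $\phi=gC_{w_\xi}$ with $g\xi=\mu$. Then $\phi\,y_\rho^{-1}=\Theta_\mu$, and (3.2) finishes the proof. ∎

**Proposition 4.** *Under (L), $\ c\big(w(\rho+b\gamma)\big)=\epsilon(w)\dim V_\gamma^\Gamma$ for all $w\in W$ and $\gamma\in Q$.*

*Proof.* By antisymmetry we may take $w=1$. The elements of $\widehat W$ that send $\rho$ to $\mu=\rho+b\gamma$ are

$$\nu\longmapsto w'\nu+b(\gamma+\rho_b-w'\rho_b),\qquad w'\in W_b .$$

Here we used $\rho-w'\rho=b(\rho_b-w'\rho_b)$, which follows from (L). The map of (A4) thus sends $\Theta_\mu$ to

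$$\operatorname{pr}(\Theta_\mu)=\sum_{w'\in W_b}\epsilon(w')\,[\mathcal A_{\gamma+\rho_b-w'\rho_b}]\in K^G(\mathcal N). \tag{4.1}$$

Choose a Borel subgroup $B\subset\Pi$, with nilradical $\mathfrak n$, such that $B\cap G_b$ has roots $-\Delta_b^+$. Since $[\mathcal A_\lambda]$ depends only on $W\lambda$, we may compute (4.1) on $G\times^B\mathfrak n$.

The Koszul complex of the subbundle $G\times^B\mathfrak u$ has class

$$\prod_{\alpha\in\Delta_b^+}(1-e^\alpha)=\sum_{w'\in W_b}\epsilon(w')\,e^{\rho_b-w'\rho_b}.$$

So (4.1) is the direct image of the line bundle $\mathcal O(\gamma)$ on $G\times^B\mathfrak u$. By Borel-Weil-Bott, it is also the direct image of the virtual bundle with fibre $V_\gamma$ under

$$G\times^\Pi\mathfrak u\longrightarrow\overline{Ge_b}.$$

By Lemma 3 and (A4), $c(\mu)$ is, up to a fixed sign, the coefficient in this class of the simple perverse coherent sheaf attached to the trivial bundle on $\mathbb O(b)$. Since $c(\rho)=1$, we get $\mathbb O(b)\subset\overline{Ge_b}$. Both orbits have codimension $2m$ in $\mathcal N$, so they coincide.

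The coefficient can now be read off on the open orbit of the support. Over this orbit the map is the finite cover $G/Z_\Pi(e_b)\to G/Z_G(e_b)$. The fibre of the direct image at $e_b$ is $\operatorname{Ind}_{Z_\Pi(e_b)}^{Z_G(e_b)}V_\gamma$.

Frobenius reciprocity for the reductive quotients shows that the trivial representation occurs in this fibre $\dim V_\gamma^\Gamma$ times. The fixed sign is $+1$, by the case $\gamma=0$. ∎

### 4.2 AD theories of type $(J^b[k],Y)$

*Proof of Theorem 1.* By Weyl's formula, the sum in (3.1) is the specialization at $t=zq^x$ of

$$\frac{\sum_\mu c(\mu)\,t^\mu\, q^{(|\mu|^2-|\rho|^2)/2\kappa}}{\sum_w\epsilon(w)\,t^{w\rho}} .$$

Each $\mu\in\widehat W\rho$ has exactly $|W_b|$ expressions $w(\rho+b\gamma)$. For each of them the exponent of $q$ is $u\big(\frac b2|\gamma|^2+(\rho,\gamma)\big)$. Insert Proposition 4 and sum over $w$ to obtain (1.2). ∎

**Example: admissible levels.** For $b\ge h$, every coefficient equals one and we recover [4]. For $b=h$, the Macdonald identity turns the sum into

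$$\operatorname{PE}\Big[-\frac{q^u}{1-q^u}\,\chi_{\rm adj}(zq^x)\Big],$$

which gives the formula of [3].

**Example: singularities without mass parameters.** In the first four rows of the table, $\Gamma$ is trivial and $\Delta_b^+$ consists of $m$ orthogonal roots. Therefore

$$\operatorname{ch}\mathcal V_Y=\frac{K_Y(z)}{2^m}\sum_{\gamma\in Q}\ \prod_{\operatorname{ht}\alpha=b}\big(1+(\alpha,\gamma)\big)\;q^{\,u\left(\frac b2|\gamma|^2+(\rho,\gamma)\right)}\chi_{b\gamma}(zq^x). \tag{4.2}$$

For $m=u=1$ and the full puncture, this is the formula conjectured in [6] and proved in [7]. The coefficient is quadratic for $E_8^{20}[k]$, and has degree $N/2-1$ for $D_N^N[k]$.

In the latter case, $\gamma=-2\varepsilon_{N-1}$ gives $\psi_\lambda=-q^{2u}$ for the symmetric traceless representation. At $u=1$ this is the known quadratic relation among the currents [8].

**Example: type $A$.** For $J=A_{N-1}$ and $b\le N$, write $N=nb+r$ with $0\le r<b$. The element $e_b$ has Jordan type $[b^n,r]$, and we may take $\Pi$ to be the stabilizer of its kernel flag. The reductive centralizer acts on $r$ of the successive quotients as $\mathbb C^n\oplus\mathbb C$, and on the others as $\mathbb C^n$. With $\gamma^{(j)}=(\gamma_j,\gamma_{j+b},\dots)$ and $s$ denoting Schur functions, we get

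$$\dim V_\gamma^\Gamma=\int_{U(n)}\ \prod_{j\le r}s_{\gamma^{(j)}}(t,1)\prod_{r<j\le b}s_{\gamma^{(j)}}(t)\;dt .$$

For $b=N-1\geq2$, this is $1$ if $\gamma_1\ge0\ge\gamma_N$, is $-1$ if $\gamma_1<0<\gamma_N$, and is zero otherwise. That is the antisymmetrization of the step function in the level $-1$ formula of [6].

## 5 Higgs branch and associated variety

We now drop condition (L).

### 5.1 Nilpotent orbits in the associated variety

Embed $W_x$ in $\widehat W$ through the action

$$w*\mu=w(\mu+\kappa x)-\kappa x .$$

The image is the stabilizer of a generic real point of $-\kappa x+\mathfrak z$. It is therefore conjugate, together with its simple reflections, to a standard parabolic subgroup.

Let $\mathbf c_f$ be the two-sided cell of $W_x$ containing $w_xw_0$. The $C_y$ with $y\le_{LR}\mathbf c_f$ span an ideal of the semisimple algebra $\mathbb Q[W_x]$. Let $\mathbf p$ be the central idempotent that generates it.

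**Lemma 5.** *We have $\mathbb O(b)\subset\overline{\mathbf d^{(u)}(f)}$ if and only if $c$ does not vanish on $\mathcal H\,\mathbf p\,\mathbb Q[P]$.*

*Proof.* The ideal $\mathcal H\mathbf p\mathcal H$ is unchanged by conjugation, so we may treat $W_x$ as standard. Let $\widehat{\mathbf c}_f$ be the cell of $\widehat W$ containing $\mathbf c_f$.

The maximal primitive ideal of $U(\mathfrak l)$ at $x/u$ has integral Weyl group $W_x$ and parameter $w_0$. By (A5), its orbit has Springer representation $j_{W_x}^{W_{\mathfrak l}}\sigma(\mathbf c_f)$. Induction of orbits corresponds to $j$-induction, so $\mathbf d^{(u)}(f)$ has Springer representation $j_{W_x}^W\sigma(\mathbf c_f)$. By (A3), it is the orbit attached to $\widehat{\mathbf c}_f$.

By Lemma 1 and (A3), the first condition thus says $y_\rho\le_{LR}\widehat{\mathbf c}_f$. By (3.2), the second says that $D_{y_\rho}$ does not vanish on $\mathcal H\mathbf p\mathcal HC_{w_\xi}$. This space lies in the span of the $C_y$ with $y\le_{LR}\widehat{\mathbf c}_f$, so the second condition implies the first.

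Conversely, suppose $y_\rho\le_{LR}y$ with $y\in\mathbf c_f$. By positivity, $C_{y_\rho}$ occurs with positive coefficient in some $\phi\,C_y\,\phi'$, where $\phi$ and $\phi'$ are products of basis elements. It still does so after right multiplication by $C_{w_\xi}$, because $C_{y_\rho}C_{w_\xi}=|W_b|C_{y_\rho}$. Since $C_y=\mathbf pC_y$, the second condition holds. ∎

*Proof of (1.3).* The first equivalence is Arakawa's [5]. We prove the second in three steps.

**Step 1: the condition is necessary.** Put $\pi_0(\mu)=\prod_{\alpha\in\Delta_0^+}(\alpha,\mu)$. For generic $z$ and $q$, the roots that are trivial on $zq^x$ are exactly those of $\Delta_0$. Apply $\prod_{\alpha\in\Delta_0^+}\partial_\alpha$ to the numerator and denominator of Weyl's formula. Then (3.1) becomes a nonzero multiple of

$$\sum_{\mu\in P}c(\mu)\,\pi_0(\mu)\,z^\mu\,q^{|\mu+\kappa x|^2/2\kappa}.$$

The last two factors are invariant under the $*$-action of $W_x$. Also $\pi_0$ is invariant under translation by multiples of $x$. So if $\mathcal V_Y\ne0$, there is a $\mu$ with

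$$c(\theta_\mu e^\mu)\ne0,\qquad \theta_\mu=\sum_{w\in W_x}\pi_0\big(w(\mu+\kappa x)\big)\,w .$$

The $W_x$-translates of $\pi_0$ span the irreducible representation $j_{W_0}^{W_x}\mathrm{sgn}=\sigma(w_x\mathbf c_f)$. The coefficient function of $\theta_\mu$ is a matrix coefficient of this representation, so $\theta_\mu$ lies in its block. By (A5), $\theta_\mu=\mathbf p\,\theta_\mu$. Lemma 5 now gives $\mathbb O(b)\subset\overline{\mathbf d^{(u)}(f)}$.

**Step 2: the condition produces a module.** Assume the condition. By Lemma 5, the function $n'(\mu)=c(g\,\mathbf p\,e^\mu)$ is nonzero for some $g\in\widehat W$.

Choose $\beta\in P$ with $\beta-x$ orthogonal to $\Delta_{\mathfrak l}$, and put $n(\nu)=n'(\nu-\kappa\beta)$ on $P+\kappa\beta$. This function is allowed, by Lemma 2. The shift turns the $*$-action into the linear action of $W_x$, for which $n\circ\mathbf p=n$.

Write $n=\sum a_\nu n_{L(\nu)}$. Let $\zeta$ be the sum of the fundamental weights orthogonal to $\Delta_{\mathfrak l}$. Among the $\nu$ of least norm with $a_\nu\neq0$, choose $\nu_1$ with $(\nu_1,\zeta)$ largest. Put $\Omega=W_x\nu_1$.

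Suppose $a_\nu n_{L(\nu)}(\mu)\ne0$ with $\mu\in\Omega$. Minimality forces $|\nu|=|\mu|$, so $\nu-\mu$ is a sum of positive roots. Maximality then forces these roots to lie in $\Delta_{\mathfrak l}$. Hence $n_{L(\nu)}(\mu)$ is the corresponding Verma coefficient of the simple $\mathfrak l$-module $L_{\mathfrak l}(\nu)$ generated by the highest weight vector.

The integral Weyl group of $L_{\mathfrak l}(\nu)$ is $W_x$, because $b$ and $u$ are coprime. It follows that

$$n|_\Omega=\sum_{\nu\in\Omega}a_\nu\, n_{L_{\mathfrak l}(\nu)}\neq0 .$$

As $n\circ\mathbf p=n$, some $n_{L_{\mathfrak l}(\nu)}$ with $a_\nu\ne0$ is nonzero on $\mathbf p\,\mathbb Q[\Omega]$. By the finite version of (3.2), its parameter $y$ satisfies $y\le_{LR}\mathbf c_f$.

By (A5), the variety of $\operatorname{Ann}L_{\mathfrak l}(\nu)$ contains the orbit with Springer representation

$$j_{W_x}^{W_{\mathfrak l}}\,j_{W_0}^{W_x}\mathrm{sgn}=j_{W_0}^{W_{\mathfrak l}}\mathrm{sgn}.$$

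This is the Richardson orbit of $\mathfrak l$ attached to $\Delta_0$. It is the orbit of $f$, since $f$ is even in $\mathfrak l$.

**Step 3: the module forces $f\in X_{\mathcal V}$.** The variety $X_{\mathcal V}$ is cut out by the images $\bar a\in\mathbb C[J]$ of homogeneous vectors $a\in I$. We may take $a$ to be a weight vector for $\mathfrak z$. If its weight is nonzero, then $\bar a(f)=0$ because $\exp\mathfrak z$ fixes $f$.

Otherwise, let $D$ be the conformal weight of $a$. Its zero mode acts on the top space of $L(\nu)$ through an element of $U(J)$ of degree at most $D$, with degree $D$ symbol $\bar a$. On $L_{\mathfrak l}(\nu)$ it acts through the Harish-Chandra projection to $U(\mathfrak l)$, whose degree $D$ symbol is $\bar a|_{\mathfrak l}$.

This action is zero, since $L(\nu)$ is a $\mathcal V$-module. Step 2 therefore gives $\bar a(f)=0$. ∎

### 5.2 Examples

To deduce (1.1) from (1.3), we must exchange the roles of $f$ and $\mathbb O(b)$. The first two examples do this and complete the proof of Theorem 2.

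**Integer levels.** For $u=1$, the map $\mathbf d=\mathbf d^{(1)}$ is Barbasch-Vogan duality. It reverses the closure order and satisfies $\mathbf d^2\mathbb O\ge\mathbb O$. So $\mathbb O(b)\le\mathbf d(f)$ is equivalent to $f\le\mathbf d\,\mathbb O(b)$, and (1.1) follows.

**Types $A$ and $D$.** Let $Y=[n_1,n_2,\dots]$ be a partition of $n$. Write $n_i=a_iu+r_i$ with $0\le r_i<u$, and put $Y^{(u)}=\sum_i[u^{a_i},r_i]$, adding the partitions part by part.

The covering dual is $Y^{(u)}$ in type $A$, and its $D$-collapse in type $D$ [11, 12]. The $D$-collapse is the largest orthogonal partition dominated by $Y^{(u)}$. The first $s$ parts of $Y^{(u)}$ add up to

$$\sum_i\min(n_i,us)=\min_{t\ge0}\Big(ust+n-\sum_{i\le t}n_i\Big).$$

In either type, $Y'\le\mathbf d^{(u)}Y$ in the dominance order therefore means

$$\sum_{i\le t}n_i+\sum_{j\le s}n'_j\le n+ust\qquad\text{for all }s,t\ge0 .$$

This condition is symmetric in $Y$ and $Y'$.

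In type $D$, both $\mathbb O(b)$ and its dual are stable under outer automorphisms, so neither is very even. Closure relations involving them are thus given by dominance. This proves (1.1).

**The theories $(D_N^N[k],Y)$.** Let $N$ be even and coprime to $k$. Then $X_{\mathcal V}\subset\mathcal N$ by [13, Theorem 1.1]. Write $N+1=au+r$ and $N-1=a'u+r'$ with $0\le r,r'<u$. We obtain

$$X_{\mathcal V_Y}=\overline{\mathbb O}_{([u^a,r]+[u^{a'},r'])_D}\cap S_Y .$$

For $u=1$ the orbit is $[2^{N-2},1^4]$, as in [8]. For $N=4$ and $u=3$ it is $[5,3]$, as in [9]. For $u\ge N-1$ it is the principal orbit, so $X_{\mathcal V}=\mathcal N$.

## 6 Conclusion

We have extended the character formula and the associated varieties of [3] to non-admissible levels. Both extensions come from the fact that the vacuum lies in the cell of $w_\xi$. Our theorems concern the VOAs. Reading them as Schur indices and Higgs branches still relies on the conjectures of [2, 3].

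Three questions remain open here.

- When (L) fails, Lemma 3 still holds, but we have not evaluated it in closed form.
- In type $E$ with $u>1$, Theorem 2 determines $X_{\mathcal V}\cap\mathcal N$, but we have not proved the symmetry of $\mathbf d^{(u)}$ that would put the answer in the form (1.1).
- We have not determined the non-nilpotent points of $X_{\mathcal V}$ at levels that are not quasi-lisse.

## A Some facts about cells

The preorder $\le_{LR}$ is generated by declaring $y'\le_{LR}y$ when $C_{y'}$ occurs in a left or right multiple of $C_y$. The identity is thus maximal. We write $\mathbf a$ for Lusztig's function and $j$ for truncated induction.

For a two-sided cell $\mathbf c$ of a finite Weyl group, $\sigma(\mathbf c)$ is its special representation. It is normalized so that the cell containing the longest element of a standard parabolic subgroup $W'$ gives $j_{W'}\mathrm{sgn}$. The zero orbit has Springer representation $\mathrm{sgn}$.

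**(A1)** The following facts are in [25].

- The structure constants of the basis $C_y$ are nonnegative.
- If $y'\le_{LR}y$, then $\mathbf a(y')\ge\mathbf a(y)$, with equality only within a two-sided cell.
- Right descent sets are constant on left cells, and left descent sets are constant on right cells.
- If $w$ is the longest element of a finite standard parabolic subgroup $W'$, then $\mathbf a(w)=\ell(w)$. The left ideal generated by $C_w$ is spanned by the $C_y$ with $y$ longest in $yW'$, and likewise on the other side.
- In the generic Hecke algebra, the coefficient of $C_{y''}$ in $C_yC_{y'}$ is invariant under $v\mapsto v^{-1}$ and has degree at most $\mathbf a(y'')$.
- If $d$ is the Duflo involution in the right cell of $y'$, the coefficient of $v^{\mathbf a(d)}C_d$ in $C_yC_{y'^{-1}}$ is $\delta_{y,y'}$.

**(A2)** Each two-sided cell of $\widehat W$ contains a right cell with no left descents in $W$ [26]. Within a two-sided cell, each left cell meets each right cell [27].

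**(A3)** Two-sided cells of $\widehat W$ correspond bijectively to nilpotent orbits, and the codimension of the orbit in $\mathcal N$ is $2\mathbf a$. If a cell contains the cell $\mathbf c$ of a finite standard parabolic subgroup $W'$, its orbit has Springer representation $j_{W'}^W\sigma(\mathbf c)$ [27]. The order $\le_{LR}$ corresponds to the closure order [15, Theorem 4].

**(A4)** For $\lambda\in Q$, let $\mathcal A_\lambda$ be the derived direct image of $\mathcal O(\lambda)$ under the Springer resolution. Its class in $K^G(\mathcal N)$ depends only on $W\lambda$. Let $\operatorname{pr}$ be the linear map that sends the element $\nu\mapsto w\nu+b\lambda$ of $\widehat W$ to $\epsilon(w)[\mathcal A_\lambda]$.

Then $\operatorname{pr}$ kills $C_y$ if $y$ has a left or right descent in $W$. Up to signs, it sends the other $C_y$ bijectively to the basis of simple perverse coherent sheaves. A Duflo involution among these $y$ goes to the sheaf attached to the trivial bundle on the orbit of its cell [15, Theorems 1 and 2, Corollary 1, Proposition 1].

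**(A5)** Let $W'$ be a finite Weyl group with longest element $w'$, and let $\mathbf c$ be a two-sided cell of $W'$. The span of the $C_y$ with $y\le_{LR}\mathbf c$ contains the block of $\sigma(w'\mathbf c)$.

Suppose that $W'$ is the integral Weyl group of a dominant $\rho$-shifted weight $\nu$ of $\mathfrak l$. The simple modules $L_{\mathfrak l}(y\nu)$ are parametrized by the $y$ that are longest modulo the stabilizer of $\nu$, and they satisfy the analogue of (3.2). For $y\in\mathbf c$, the variety of $\operatorname{Ann}L_{\mathfrak l}(y\nu)$ is the closure of the orbit with Springer representation $j_{W'}^{W_{\mathfrak l}}\sigma(w'\mathbf c)$. This closure grows as $\mathbf c$ decreases [28].
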